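\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\mt}{\widetilde{M}}
\newcommand{\bd}{\partial_\infty\widetilde{M}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\cell}{\mathfrak{c}}
\newcommand{\bfO}{\mathbf{O}}
\newcommand{\id}{\operatorname{id}}

\title{The growth of verbal and Diophantine sets in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
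Let $\Gamma$ be the fundamental group of a closed negatively curved manifold whose geodesic flow has entropy $\delta$. Let $S\neq\Gamma$ be a subset defined by the solvability of a system of equations, such as the set of values of a word or a product of conjugacy classes. We prove that the number of elements of $S$ with displacement at most $T$ is a polynomial in $T$ times $e^{\delta T/2}$, up to an exponentially smaller error, and we determine when the polynomial vanishes. A similar formula holds for closed geodesics. The case of products of commutators or of squares answers, for these actions, two questions of Chakraborty, Choi and Nag.
\end{abstract}

\maketitle

\section{Introduction}

{\bf Statement of the main results.}
Throughout, $M$ is a closed smooth Riemannian manifold of negative curvature, $\Gamma$ is its fundamental group, acting on the universal cover $\mt$, and $\delta$ is the topological entropy of its geodesic flow. By a theorem of Margulis \cite{Mar}, the number of points of an orbit $\Gamma\cdot y$ in the ball $B_T(x)$ is asymptotic to a constant times $e^{\delta T}$. We study this count when $\Gamma$ is replaced by a subset cut out by equations.

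A set $S\subset\Gamma$ is \emph{Diophantine} if there are words $W_1,\dots,W_q$ in unknowns $g,z_1,\dots,z_m$, with coefficients in $\Gamma$, such that
\[
S=\{g\in\Gamma:\ W_1=\dots=W_q=\id \text{ for some } z_1,\dots,z_m\in\Gamma\}.
\]
Conjugacy classes and their finite products are Diophantine. So is the \emph{verbal set} $w(\Gamma)$, consisting of all values of an arbitrary word $w$.

\begin{introthm}\label{thmA}
Let $S\neq\Gamma$ be Diophantine. There is $\kappa>0$ such that for all $x,y\in\mt$ there is a polynomial $P$ with
\[
\#(B_T(x)\cap S\cdot y)=P(T)\,e^{\frac{\delta}{2}T}+\bfO\big(e^{(\frac\delta2-\kappa)T}\big).
\]
The polynomial is nonzero if and only if $S$ contains a set $a\,\mathcal C\,b$, where $a,b\in\Gamma$ and $\mathcal C$ is a nontrivial conjugacy class or the set of all squares. If $S$ contains no such set, the count is at most $T^{\bfO(1)}e^{\frac\delta3T}$.
\end{introthm}

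We identify oriented closed geodesics, primitive or not, with nontrivial conjugacy classes.

\begin{introthm}\label{thmB}
Let $S\neq\Gamma$ be Diophantine and invariant under conjugation. There are $\kappa>0$ and a polynomial $P$ such that the number of closed geodesics in $S$ of length at most $T$ is
\[
\int_1^T P(t)\,e^{\frac\delta2t}\,\frac{dt}{t}+\bfO\big(e^{(\frac\delta2-\kappa)T}\big).
\]
\end{introthm}

If the exponent sums of a word $w$ have greatest common divisor $1$, then $w(\Gamma)=\Gamma$. For every other nontrivial word the growth rate is exactly $\delta/2$. Below, $G_n^+$ (resp. $G_n^-$) denotes the set of elements that are products of $n$, and no fewer, commutators (resp. squares).

\begin{introcor}\label{corC}
Let $S=w(\Gamma)$ for a nontrivial word $w$ whose exponent sums do not have greatest common divisor $1$, or let $S=G_n^\pm$ with $n\geq1$. Then the asymptotic formulas of Theorems \ref{thmA} and \ref{thmB} hold for $S$, and the polynomial in the first is nonzero. In particular,
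\[
\#(B_T(x)\cap S\cdot y)\sim c\,T^k e^{\frac\delta2T}
\]
for some $c>0$ and some integer $k\geq0$.
\end{introcor}

\medskip
{\bf Previous works.}
Orbit counting in one conjugacy class goes back to Huber \cite{Hub}. Parkkonen and Paulin \cite{PP15} showed that in variable curvature the count lies between two constant multiples of $e^{\delta T/2}$. Honaryar \cite{Hon} obtained its asymptotics, with an exponential error term, for surfaces and for sufficiently pinched manifolds. Baumgartner and Pollicott \cite{BP} treat convex cocompact actions on $\mathrm{CAT}(-1)$ spaces.

Park \cite{Par} counted conjugacy classes of commutators in free groups. Erlandsson and Souto \cite{ES} found the leading term for closed geodesics in $G_n^+$ on a closed hyperbolic surface. Recently Chakraborty, Choi and Nag \cite{CCN} asked whether, for a proper action of growth rate $\delta$, the numbers of elements and of conjugacy classes in $G_n^\pm$ are asymptotic to $c\,T^ke^{\delta T/2}$. They proved this for free groups with the standard metric, along even $T$. For hyperbolic groups they proved it up to multiplicative constants, with
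\[
k=6n-2,\ \ 3n-2\ \text{ for elements of } G_n^+,\ G_n^-, \qquad k=6n-4,\ \ 3n-4\ \text{ for conjugacy classes}.
\]
These bounds are stated for word metrics, and \cite[Section 1.1]{CCN} notes that the proofs apply to all geometric actions. They identify the degrees of the polynomials in Corollary \ref{corC}. Both questions therefore have a positive answer for the action of $\Gamma$ on $\mt$, with conjugacy classes measured by the length of the closed geodesic. We use \cite{CCN} only for this identification.

All these counts concern a single equation in which each unknown appears twice. For general systems, Kharlampovich and Myasnikov \cite{KM}, following Bestvina and Feighn, showed that a definable subset of a free group, or else its complement, consists of words with long repeated pieces. We know of no earlier asymptotic formula for a general verbal or Diophantine set.

\medskip
{\bf Adjusted counts.}
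The key idea of \cite{Hon} is that the displacement of $z^{-1}\gamma z$ is twice the length of a certain geodesic segment, adjusted by H\"older functions of the directions at its two ends, and that mixing can count adjusted lengths. We apply this idea to all variables of a quadratic word at once, and we state our main technical result in adjusted form.

Fix $o\in\mt$, put $|\gamma|=d(o,\gamma o)$, and write $(p|q)$ for the Gromov product based at $o$. Call $\gamma,\gamma'\in\Gamma$ \emph{$s$--close} if
\[
(\gamma o|\gamma'o)\geq s\quad\text{and}\quad(\gamma^{-1}o|\gamma'^{-1}o)\geq s .
\]
This forces $|\gamma|,|\gamma'|\geq s$. A bounded function $F\colon\Gamma\to\RR$ is \emph{$\alpha$--H\"older at infinity} if $F(\gamma)-F(\gamma')=\bfO(e^{-\alpha s})$ whenever $\gamma,\gamma'$ are $s$--close.

\begin{introthm}\label{thmD}
Let $S\neq\Gamma$ be Diophantine and let $\alpha>0$. There is $\kappa>0$ such that, whenever $\theta$ and $F$ are $\alpha$--H\"older at infinity, there is a polynomial $P$ with
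\[
\sum_{g\in S,\ |g|-F(g)\leq T}\theta(g)=P(T)\,e^{\frac\delta2T}+\bfO\big(e^{(\frac\delta2-\kappa)T}\big).
\]
\end{introthm}

The proof has two ingredients. Proposition \ref{structure} shows that $S$ is a union of value sets of quadratic words with coefficients, and that long coefficients are rare. These value sets are infinite in number and overlap heavily. Proposition \ref{stability} shows that a suitably weighted number of representations of an element depends, generically and up to a small error, only on the short data of one representation and on the directions at the ends of its long variables. The multiplicity thus becomes one more adjustment.

\medskip
{\bf Remarks.}
\begin{enumerate}[(i)]
\item The main outside inputs are the canonical representatives of Rips and Sela (Theorem \ref{rs}) and exponential mixing (Theorem \ref{mixing}). The latter is classical for surfaces and locally symmetric manifolds. In general we take it from Stoyanov's preprint \cite{Sto}.
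\item The shortening step in Lemma \ref{pattern} is Makanin's \cite{Mak}, in a form close to \cite{AHT}. Counting through quadratic words with little cancellation is the method of \cite{Par,ES,CCN}. Appendix \ref{appendix} and the passage from elements to closed geodesics adapt arguments of Roblin \cite{Rob}; see also \cite{PP17}.
\item Diophantine sets are closed under intersection. By inclusion--exclusion, the asymptotic formula of Theorem \ref{thmA} holds for any Boolean combination of them, or else for its complement.
\item We do not compute the degree of $P$ for a general $S$, and our $\kappa$ depends on $S$.
\end{enumerate}

\medskip
{\bf Notation and conventions.}
Implied constants may depend on $M$, $o$, $S$ and on the data fixed in the statement at hand. They never depend on the scales $r,s,s',L,T$, which are assumed large. We write $T^{\bfO(1)}$ for a quantity bounded by a fixed polynomial in $T$.

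\section{Background}

We rescale the metric so that the curvature is at most $-1$. The group $\Gamma$ is torsion-free, hyperbolic and non-elementary. The Gromov product extends to $\mt\cup\bd$, where it satisfies
\begin{equation}\label{strong}
e^{-(p|q)}\leq e^{-(p|p')}+e^{-(p'|q)};
\end{equation}
see \cite{NS}. Thus $d_o(\xi,\eta)=e^{-(\xi|\eta)}$ is a metric on $\bd$, and
\begin{equation}\label{perturb}
(p|q)\leq A\ \text{ and }\ (q|q')\geq s\geq A+1\quad\Longrightarrow\quad (p|q')=(p|q)+\bfO(e^{A-s}).
\end{equation}

Let $\FF$ be the free group on a finite generating set of $\Gamma$, and write $\bar z\in\Gamma$ for the image of $z\in\FF$. A word is \emph{$\lambda$--quasigeodesic} if each of its subwords $v$ has at most $\lambda|\bar v|+\lambda$ letters. Free reduction preserves this property. We use the following standard facts.
\begin{enumerate}[(G1)]
\item The number of $k$--tuples in $\Gamma$ of total length at most $t$ is $\bfO((1+t)^ke^{\delta t})$.
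\item A unit speed path whose length exceeds the distance between its endpoints by $\bfO(1)$ stays within $\bfO(1)$ of the unit speed geodesic joining them. If a geodesic segment lies within $\bfO(1)$ of another geodesic, then some isometry between their parameters matches points at distance $\bfO(1)$.
\item If $\gamma\neq\id$ has axis $L_\gamma$ and translation length $\ell(\gamma)$, then $d(p,\gamma p)=\ell(\gamma)+2d(p,L_\gamma)+\bfO(1)$.
\item If a $\lambda$--quasigeodesic word $z$ is cut into subwords $z_1,\dots,z_k$, then $\sum|\bar z_i|\leq|\bar z|+\bfO_\lambda(k)$.
\end{enumerate}

\begin{theorem}[{\cite[Sections 3 and 4]{RS}; for the quasigeodesic property see also \cite{Dah,CE}}]\label{rs}
For every $q$ there are $\lambda$ and $b$ with the following property. Suppose that $g_1,\dots,g_m\in\Gamma$ satisfy $q$ relations of the form $g_ig_jg_k=\id$. Then there are $\lambda$--quasigeodesic words $z_i$ with $\bar z_i=g_i$ such that, for each relation,
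\[
z_i=l_1c_1l_2^{-1},\qquad z_j=l_2c_2l_3^{-1},\qquad z_k=l_3c_3l_1^{-1}\qquad\text{in }\FF,
\]
for some words $l_1,l_2,l_3$ and some words $c_1,c_2,c_3$ of length at most $b$ with $\bar c_1\bar c_2\bar c_3=\id$.
\end{theorem}

Let $\mathcal G_t$ be the geodesic flow and $m_{\rm BM}$ its Bowen--Margulis probability measure. Let $\mu$ be the Patterson--Sullivan measure seen from $o$, normalized to match $m_{\rm BM}$.

\begin{theorem}[\cite{Dol} for surfaces, \cite{Moo} for locally symmetric manifolds, \cite{Sto} in general]\label{mixing}
For each $\alpha\in(0,1)$ there is $\kappa>0$ such that, for $\alpha$--H\"older functions $f_1,f_2$ on $T^1M$ and $t\geq0$,
\[
\int f_1\cdot(f_2\circ\mathcal G_t)\,dm_{\rm BM}=\int f_1\,dm_{\rm BM}\int f_2\,dm_{\rm BM}+\bfO(e^{-\kappa t}\|f_1\|_\alpha\|f_2\|_\alpha).
\]
\end{theorem}

For $\gamma\neq\id$, let $\xi(\gamma)\in\bd$ be the endpoint of the ray from $o$ through $\gamma o$. For a Lipschitz function $\psi$ on $\bd$, let $\|\psi\|$ be the sum of its supremum norm and its Lipschitz constant. Mixing enters only through the next statement, which is proved in Appendix \ref{appendix}.

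\begin{proposition}\label{sector}
There is $\kappa_0\in(0,\delta)$ such that, for all Lipschitz $\psi_1,\psi_2\geq0$ and all $t\geq0$,
\[
\sum_{0<|\gamma|\leq t}\psi_1(\xi(\gamma))\,\psi_2(\xi(\gamma^{-1}))=\mu(\psi_1)\mu(\psi_2)\frac{e^{\delta t}}{\delta}+\bfO\big(\|\psi_1\|\|\psi_2\|e^{(\delta-\kappa_0)t}\big).
\]
\end{proposition}

\section{H\"older continuity at infinity}

In this section we show that the length lost in a product depends only on the ends of its long factors. The \emph{defect} of a product $\gamma_1\cdots\gamma_n$ is $\sum|\gamma_i|-|\gamma_1\cdots\gamma_n|$.

\begin{lemma}\label{onefactor}
Fix $A>0$. For $p,q\in\mt$ put $\Delta(\gamma)=d(o,p)+|\gamma|+d(o,q)-d(p,\gamma q)$. If $\Delta(\gamma)\leq A$ and $\gamma'$ is $s$--close to $\gamma$, then
\[
\Delta(\gamma')=\Delta(\gamma)+\bfO(e^{-s})\quad\text{and}\quad(\gamma q|\gamma'q)_p\geq s-\bfO(1),
\]
uniformly in $p$ and $q$.
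\end{lemma}

\begin{proof}
We have $\Delta(\gamma)=2(\gamma^{-1}o|q)+2(p|\gamma q)$, so both terms are bounded. By \eqref{perturb}, the first changes by $\bfO(e^{-s})$ when $\gamma'$ replaces $\gamma$. Next, $(\gamma o|\gamma q)=|\gamma|-(\gamma^{-1}o|q)\geq s-\bfO(1)$, and likewise for $\gamma'$. Hence \eqref{strong} gives $(\gamma q|\gamma'q)\geq s-\bfO(1)$, and the second term also changes by $\bfO(e^{-s})$. The last claim follows from the identity
\[
(\gamma q|\gamma'q)_p=(\gamma q|\gamma'q)+d(o,p)-(p|\gamma q)-(p|\gamma'q).\qedhere
\]
\end{proof}

\begin{lemma}\label{splice}
Fix $n$ and $A$. Suppose that $\gamma_1\cdots\gamma_n$ has defect at most $A$, and that each $\gamma_i'$ is equal or $s$--close to $\gamma_i$. Then the defects of $\gamma_1\cdots\gamma_n$ and $\gamma'_1\cdots\gamma'_n$ differ by $\bfO(e^{-s})$, and the two products are equal or $(s-\bfO(1))$--close.
\end{lemma}

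\begin{proof}
By \eqref{strong} we may change one factor at a time. Write the product as $a\gamma b$, where $\gamma$ is the factor to be changed. Its defect is the sum of three nonnegative numbers: the defects of the products forming $a$ and $b$, and $\Delta(\gamma)$ for $p=a^{-1}o$, $q=bo$. Apply Lemma \ref{onefactor} to this product and to its inverse.
\end{proof}

Fix a compactly supported Lipschitz function $f\geq0$ on $\mt$ with $\sum_\gamma f\circ\gamma=1$. For $\gamma\neq\id$ put
\begin{equation}\label{axisweights}
\theta_0(\gamma)=\int_{L_\gamma}f,\qquad F_0(\gamma)=\min\{|\gamma|-\ell(\gamma),\,A\}.
\end{equation}
Here $A$ is so large that $F_0(\gamma)=|\gamma|-\ell(\gamma)$ whenever $\theta_0(\gamma)\neq0$. Set $\theta_0(\id)=F_0(\id)=0$.

\begin{lemma}\label{examples}
The functions $\gamma\mapsto|\gamma|-d(x,\gamma y)$, $\theta_0$ and $F_0$ are $1$--H\"older at infinity.
\end{lemma}

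\begin{proof}
For the first function, use Lemma \ref{onefactor} with $p=x$ and $q=y$.

Let $\gamma,\gamma'$ be $s$--close. If both axes are far from $o$, then $\theta_0=0$ and $F_0=A$ at both elements, by (G3). So assume $d(o,L_\gamma)=\bfO(1)$. By (G3), the defect of $\gamma\cdot\gamma$ is $2d(o,L_\gamma)+\bfO(1)$, and similarly for $\gamma'$. Lemma \ref{splice} therefore gives $d(o,L_{\gamma'})=\bfO(1)$.

The fixed points $\gamma^\pm$ now satisfy $(\gamma^{\pm1}o|\gamma^\pm)\geq s-\bfO(1)$, as do those of $\gamma'$. Hence $(\gamma^\pm|\gamma'^\pm)\geq s-\bfO(1)$. Since $|\gamma|-\ell(\gamma)=2(\gamma^{-1}o|\gamma^+)$, the claim for $F_0$ follows from \eqref{perturb}. The two axes stay within $\bfO(1)$ of each other for a time $s-\bfO(1)$ on either side of $o$. They are therefore within $\bfO(e^{-s})$ near the support of $f$ (see \cite[Lemma 3.7]{Hon}), which gives the claim for $\theta_0$.
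\end{proof}

\section{Reduction to quadratic words}

From now on $S\neq\Gamma$ is a fixed Diophantine set. A \emph{template} is a formal product
\[
Q=u_0\,y_1\,u_1\cdots y_{2p}\,u_{2p}.
\]
Its \emph{coefficients} $u_i$ lie in $\Gamma$, each $y_i$ is one of $Y_1^{\pm1},\dots,Y_p^{\pm1}$, and each \emph{variable} $Y_e$ accounts for exactly two of the $y_i$, with any signs. The template is \emph{admissible} if $Q(\gamma)\in S$ for every $\gamma=(\gamma_e)\in\Gamma^p$. A \emph{representation} is a pair $\rho=(Q,\gamma)$ with $Q$ admissible. Its value, coefficient length, size and defect are
\[
g(\rho)=Q(\gamma),\qquad t(\rho)=\sum|u_i|,\qquad\|\rho\|=t(\rho)+2\sum|\gamma_e|,\qquad D(\rho)=\|\rho\|-|g(\rho)|.
\]
To \emph{freeze} a variable is to substitute its value and absorb the result into the coefficients. This preserves admissibility and does not increase the defect.

\begin{proposition}\label{structure}
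There are constants $N$ and $C$ for which the following holds. To each $g\in S$ one can assign a word $U$ in at most $N$ letters, elements $\zeta_f\in\Gamma$ (one for each letter) with $g=U(\zeta)$, and a representation $\rho_g$ of $g$, so that:
\begin{enumerate}[(i)]
\item $\rho_g$ is obtained from $(U,\zeta)$ by freezing some of the letters, and $D(\rho_g)\leq C$;
\item $\sum_f|\zeta_f|\leq\frac12|g|-\frac16t(\rho_g)+C$;
\item only $T^{\bfO(1)}$ words $U$ are assigned to elements with $|g|\leq T$.
\end{enumerate}
\end{proposition}

Since $(U,\zeta)$ determines $g$, this proposition and (G1) give, for every $r\geq0$,
\begin{equation}\label{longcoef}
\#\{g\in S:\ |g|\leq T,\ t(\rho_g)\geq r\}\leq T^{\bfO(1)}e^{\frac\delta2T-\frac\delta6r}.
\end{equation}

The proof needs some terminology. Spell a word $z$ with $n$ letters along $[0,n]$, one letter on each unit interval $[i-1,i]$. A \emph{pattern} consists of some \emph{pairings}, which are isometries between subintervals with integer endpoints, and some \emph{marked} unit intervals. A \emph{labelling} gives each unit interval an element of $\FF$, and gives the reversed interval the inverse element. It is \emph{compatible} if all pairings preserve labels and it agrees with $z$ on the marked intervals.

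\begin{lemma}\label{pattern}
There are $k$ and $\lambda$ such that every $g\in S$ equals $\bar z$ for a reduced $\lambda$--quasigeodesic word $z$ carrying a pattern with at most $k$ pairings and $k$ marks, with the following two properties. The word $z$ is itself a compatible labelling, and the product of the labels of any compatible labelling maps into $S$.
\end{lemma}

\begin{proof}
After adding unknowns, the system defining $S$ consists of relations $g_ig_jg_l=\id$ and of conditions prescribing some of the $g_i$, with $g=g_1$. Apply Theorem \ref{rs} to a solution and reduce all the words. Split each identity $z_i=lcl'^{-1}$ into two by naming the reduced form of $lc$.

We obtain boundedly many reduced words, subject to boundedly many identities $v_1v_2v_3=1$ among them and their inverses. The words $c$, and the words $z_i$ for prescribed $g_i$, have bounded length; call them constant. Any solution of the same identities in $\FF$, with the same constant words, maps to a solution of the original system.

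Spell all these words one after another along an interval $[0,n']$, starting with $z=z_1$, which occupies $[0,n]$. Mark the letters of the constant words. An identity $v_1v_2v_3=1$ among reduced words means that $v_1=w_1w_2^{-1}$, $v_2=w_2w_3^{-1}$, $v_3=w_3w_1^{-1}$ without cancellation. Record it by three pairings. Then every compatible labelling of $[0,n']$ solves all the identities, so its product over $[0,n]$ maps into $S$.

It remains to pass from $n'$ to $n'-1$ without increasing the number of pairings or marks, in such a way that the letters stay compatible and every compatible labelling of $[0,n'-1]$ extends to one of $[0,n']$. Let $\iota=[n'-1,n']$.

Suppose that the domain and the range of a pairing both contain $\iota$. Then they coincide, so the pairing is the identity or a reflection. Delete the identity. A reflection cannot reverse a unit interval, because no letter equals its inverse, so we may restrict it to the upper half of its domain. After inverting some pairings, $\iota$ lies in no range.

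If $\iota$ lies in no domain either, delete it. Otherwise, let $\varphi$ have the longest domain among the pairings defined on $\iota$. Replace every other such pairing $\psi$ by $\psi\circ\varphi^{-1}$, defined on $\varphi(\operatorname{dom}\psi)$. If $\iota$ is marked, move the mark to $\varphi(\iota)$. This does not change the set of compatible labellings. The only remaining condition involving $\iota$ is that it has the same label as $\varphi(\iota)$. So we may delete $\iota$ from $[0,n']$ and from the domain of $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
Take $z$ and its pattern on $[0,n]$ from Lemma \ref{pattern}. Call a point \emph{singular} if it is $0$, $n$, or an endpoint of a domain, a range or a marked interval. There are at most $6k+2$ singular points. Their images under all compositions of pairings and their inverses cut $[0,n]$ into \emph{blocks}. Each pairing maps the blocks in its domain onto blocks. We call the resulting equivalence classes of blocks \emph{families}.

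Given a block, take a shortest chain of pairings and inverses that carries its left endpoint to a singular point. Before the last step is completed, the point is nonsingular, hence interior to the domain of the next map. So the chain carries the whole block along. Every family therefore contains a block with a singular endpoint, and there are at most $N=12k+4$ families.

No chain maps a block onto itself with reversed orientation, since a nontrivial element of $\FF$ differs from its inverse. Giving each family a letter, we can thus read the sequence of blocks as a word $U$, which depends only on the pattern. Let $\zeta_f$ be the image in $\Gamma$ of the subword of $z$ on a positively oriented block of the family $f$. Then $g=U(\zeta)$. Since $n=\bfO(|g|+1)$ and there are $(n+2)^{\bfO(1)}$ patterns, (iii) holds.

Call a family marked if it contains a marked interval. Its blocks then have length one, so $|\zeta_f|=\bfO(1)$. The labels on the blocks of the unmarked families can be chosen freely, one block in each family. Hence $U(\zeta')\in S$ whenever $\zeta'_f=\zeta_f$ for all marked $f$. In particular no unmarked family has just one block, for then $S$ would contain a set $a\Gamma b=\Gamma$.

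Let $E$ be the set of unmarked families with exactly two blocks, and freeze all other letters. The result is a representation $\rho_g$, and $D(\rho_g)=\bfO(1)$ by (G4). Each unmarked family outside $E$ has at least three blocks. Choose three, and cut the coefficient words at their endpoints. Applying (G4) again, we get
\[
3\sum_{f\notin E}|\zeta_f|\leq t(\rho_g)+\bfO(1),\qquad 2\sum_{f\in E}|\zeta_f|\leq|g|-t(\rho_g)+\bfO(1).
\]
These two inequalities give (ii).
\end{proof}

\section{Generic elements}

Let $\rho=(Q,\gamma)$ be a representation of $g$ with at most $N$ variables and $D(\rho)\leq C+2$. Let $a_i$ and $b_i$ be the values of the prefixes of $Q$ that end just before and just after $y_i$. Let $c_\rho\colon[0,\|\rho\|]\to\mt$ be the unit speed broken geodesic through $o,a_1o,b_1o,a_2o,\dots,go$. Let $c_g(\tau)$ be the point of $[o,go]$ at distance $\min\{\tau,|g|\}$ from $o$. By (G2) there is a constant $B$ with
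\begin{equation}\label{track}
d(c_\rho(\tau),c_g(\tau))\leq B\qquad\text{for all }\tau\in[0,\|\rho\|].
\end{equation}
The representation is determined by the sequence $(y_i)$ and the elements $a_i,b_i$. Hence
\begin{equation}\label{fewreps}
g\text{ has }\bfO((1+|g|)^{4N})\text{ such representations.}
\end{equation}

We call the indices $1\leq i\leq2p$ the \emph{sides} of $\rho$. Let $J_i$ be the interval on which $c_\rho$ runs from $a_io$ to $b_io$. Let $i^*$ be the other side with the same variable $Y_e$, and define $\varepsilon_i=\pm1$ by $y_{i^*}=y_i^{\varepsilon_i}$. Put $f_i=a_i$ if $y_i=Y_e$, and $f_i=b_i$ otherwise, so that $c_\rho(J_i)=f_i[o,\gamma_eo]$. Finally put $h_i=f_{i^*}f_i^{-1}$, and let $\sigma_i$ be the isometry of $\RR$ of slope $\varepsilon_i$ that maps $J_i$ onto $J_{i^*}$. Then
\begin{equation}\label{pairing}
h_ic_\rho(\tau)=c_\rho(\sigma_i\tau)\ \text{ on }J_i,\qquad
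(h_ia_i,h_ib_i)=\begin{cases}(a_{i^*},b_{i^*})&\text{if }\varepsilon_i=1,\\ (b_{i^*},a_{i^*})&\text{if }\varepsilon_i=-1.\end{cases}
\end{equation}
The intervals $J_i$ have disjoint interiors. So \eqref{track} shows that $h_i\neq\id$ when $J_i$ is long.

We say that $g$ is \emph{$r$--generic} if, for each subsegment $I\subset[o,go]$ of length $r$, there is at most one $h\neq\id$ such that $hI$ lies in the $2B$--neighbourhood of $[o,go]$.

\begin{proposition}\label{generic}
There is $\kappa_1>0$ such that at most $T^{\bfO(1)}e^{\frac\delta2T-\kappa_1r}$ elements $g\in S$ with $|g|\leq T$ fail to be $r$--generic.
\end{proposition}

Fix $k$ and $A$. We say that $(\zeta_1,\dots,\zeta_k)\in\Gamma^k$ has an \emph{overlap of length $r$} if there are $e,e'$ and $h\in\Gamma$, with $e\neq e'$ or $h\neq\id$, such that $h$ moves a subsegment $I\subset[o,\zeta_eo]$ of length $r$ into the $A$--neighbourhood of $[o,\zeta_{e'}o]$.

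\begin{lemma}\label{overlap}
At most $R^{\bfO(1)}e^{\delta R-\delta r/8}$ tuples of total length at most $R$ have an overlap of length $r$.
\end{lemma}

\begin{proof}
Given a subsegment $I'\subset[o,\zeta_{e'}o]$, we can write $\zeta_{e'}=aub$ with $ao$ and $auo$ within $\bfO(1)$ of the endpoints of $I'$. Then $a$, $b$ and the other coordinates have total length at most $R-|I'|+\bfO(1)$. By (G1) it suffices to choose $I'$, of length $r/8$ or $r/2$, so that these data leave at most $R^{\bfO(1)}e^{\delta(|I'|-r/8)}$ possibilities for $u$. By (G2), $h$ acts on $I$, up to a bounded error, as an isometry $\tau\mapsto\varepsilon\tau+c$ of arclength parameters.

If $e\neq e'$, take $I'$ of length $r/8$ in the image of $I$. The points $h^{-1}ao$ and $h^{-1}auo$ lie within $\bfO(1)$ of $[o,\zeta_eo]$. So there are $\bfO(R^2)$ possibilities for $u=(h^{-1}a)^{-1}(h^{-1}au)$.

If $e=e'$, and $\varepsilon=-1$ or $|c|\geq r/8$, then $I$ has a subsegment of length $r/8$ whose interior is disjoint from its image. Let $I'$ be the later of the two. The previous argument applies, using $h$ or $h^{-1}$, with $[o,ao]$ in place of $[o,\zeta_eo]$.

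Finally let $e=e'$, $\varepsilon=1$ and $|c|<r/8$. Then $h\neq\id$ moves each point of $I$ by at most $r/8+\bfO(1)$. By (G3), $I$ lies within $r/16+\bfO(1)$ of $L_h$, so its middle half $I'$ lies within $\bfO(1)$ of $L_h$. There are $\bfO(e^{\delta r/8})$ possibilities for $a^{-1}ha$, because its length is at most $r/8+\bfO(1)$. For each of them there are $\bfO(R)$ possibilities for $u$, because $uo$ lies within $\bfO(1)$ of its axis. As $|I'|=r/2$, this suffices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
By \eqref{longcoef} we may assume that $t(\rho_g)<r/6$. Suppose that two distinct nontrivial elements $h,h'$ move $c_g(J)$ into the $2B$--neighbourhood of $[o,go]$, where $|J|=r$. By (G2) they act on $J$, up to a bounded error, by isometries $\sigma,\sigma'$.

Consider the sides of $\rho_g$. The set of $\tau\in J$ for which one of $\tau,\sigma\tau,\sigma'\tau$ lies in no $J_i$ has measure at most $r/2+\bfO(1)$. There are at most $12N$ values of $\tau$ for which one of these three points is an endpoint of some $J_i$. Hence there is $J'\subset J$ of length $r/(40N)$ such that each of $J',\sigma J',\sigma'J'$ lies in the interval of a single side.

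Let $J'\subset J_i$. One of $h,h'$ differs from $h_i$; say $h\neq h_i$, and let $\sigma J'\subset J_j$. Let $Y_e$ and $Y_{e'}$ be the variables of $i$ and $j$. Then $f_j^{-1}hf_i$ moves a subsegment of $[o,\zeta_eo]$ of length $|J'|$ within $\bfO(1)$ of $[o,\zeta_{e'}o]$. If $e=e'$, then $j\in\{i,i^*\}$, and $f_j^{-1}hf_i\neq\id$ because $h\neq\id,h_i$. So $\zeta$ has an overlap of length $r/(40N)$. We conclude by Lemma \ref{overlap} and parts (ii) and (iii) of Proposition \ref{structure}.
\end{proof}

\section{The weight functions}

Fix a large $r$. Let $\calR$ be the set of representations $\rho=(Q,\gamma)$ such that:
\begin{enumerate}[(R1)]
\item $Q$ has at most $N$ variables and $t(\rho)\leq(4N+1)r$;
\item $|\gamma_e|\geq2r$ for every $e$;
\item if $y_i$ and $y_{i+1}$ belong to different variables, then neither $y_iu_iy_{i+1}$ nor its inverse occurs at a second place in $Q$.
\end{enumerate}
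Let $\phi\colon\RR\to[0,1]$ be a Lipschitz function that equals $1$ on $(-\infty,C]$ and $0$ on $[C+1,\infty)$. For $g\in S$ and $\rho\in\calR$, define
\[
m(g)=\sum_{\rho\in\calR,\ g(\rho)=g}\phi(D(\rho)),\qquad\Phi(\rho)=\frac{\phi(D(\rho))}{\max\{1,m(g(\rho))\}}.
\]
The weights $\Phi(\rho)$ of the representations of $g$ add up to $\min\{1,m(g)\}$.

\begin{lemma}\label{exists}
If $t(\rho_g)<r$, then $m(g)\geq1$.
\end{lemma}

\begin{proof}
Freeze the variables of $\rho_g$ whose values have length less than $2r$. Then (R1) and (R2) hold. If (R3) fails, the two occurrences use the four sides of the two variables involved. Replace $y_iu_iy_{i+1}$ by a single new variable. The set of values of the template is unchanged, and neither $t$ nor $D$ increases. The value of the new variable has length at least $4r-C\geq2r$. After at most $N$ such steps we reach a representation of $g$ in $\calR$ with defect at most $C$.
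\end{proof}

Put $K=8N+2$. The rest of this section proves that $\Phi$ depends only on the ends of the long variables.

\begin{proposition}\label{stability}
Let $s\geq20Kr$. Let $\rho=(Q,\gamma)$ and $\rho'=(Q,\gamma')$ lie in $\calR$, with $D(\rho)\leq C+1$ and each $\gamma'_e$ equal or $s$--close to $\gamma_e$. If $g(\rho)$ and $g(\rho')$ are $r$--generic and have length at most $3L$, then
\[
\Phi(\rho')=\Phi(\rho)+\bfO(L^{4N}e^{-s/2}).
\]
\end{proposition}

We first compare two representations of the same element. Objects attached to $\hat\rho$ carry a hat.

\begin{lemma}\label{match}
Let $\rho,\hat\rho\in\calR$ be representations of an $r$--generic element $g$, both with defect at most $C+2$. For each side $i$ of $\rho$ with $|J_i|>Kr$ there is a side $j$ of $\hat\rho$ such that the endpoints of $\hat J_j$ are within $Kr$ of those of $J_i$, and
\begin{equation}\label{agree}
\hat h_j=h_i,\qquad\hat\varepsilon_j=\varepsilon_i,\qquad\hat\sigma_j=\sigma_i+\bfO(1).
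\end{equation}
\end{lemma}

\begin{proof}
Say that sides $i$ of $\rho$ and $j$ of $\hat\rho$ are \emph{attached} if $|J_i\cap\hat J_j|\geq2r$. In that case, by \eqref{track} and \eqref{pairing}, both $h_i$ and $\hat h_j$ move some subsegment of $[o,go]$ of length $r$ into the $2B$--neighbourhood of $[o,go]$. Neither is trivial, so they are equal. The same two equations then give $\hat\sigma_j=\sigma_i+\bfO(1)$ on $J_i\cap\hat J_j$. Thus \eqref{agree} holds for attached sides.

We claim that at most one side is attached to $i$. Suppose there are two. By (R2), any side between them is also attached to $i$. So two consecutive sides $j,j+1$ are attached to $i$, and $\hat h_j=\hat h_{j+1}=h_i$. They belong to different variables, since otherwise $h_i=h_i^{-1}$, whereas $\Gamma$ is torsion-free.

By \eqref{agree}, the intervals of $j^*$ and $(j+1)^*$ both meet $J_{i^*}$. A side $l$ strictly between them would be attached to $i^*$, so that $\hat\sigma_l=\sigma_i^{-1}+\bfO(1)$. Then $\hat J_{l^*}$ would lie, up to $\bfO(1)$, in the gap between $\hat J_j$ and $\hat J_{j+1}$. This is impossible, because $\hat J_{l^*}$ has length at least $2r$ and the gap contains no side. Hence $(j+1)^*=j^*+\varepsilon_i$.

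By \eqref{pairing}, $h_i$ carries $\hat b_j$ and $\hat a_{j+1}$ to the corresponding ends of the sides $j^*$ and $(j+1)^*$. The coefficient between those sides is therefore $\hat u_j^{\varepsilon_i}$. So $(\hat y_j\hat u_j\hat y_{j+1})^{\varepsilon_i}$ occurs there, contradicting (R3). This proves the claim.

The sides of $\hat\rho$ that are not attached to $i$ cover at most $4Nr$ of $J_i$, and its coefficients cover at most $(4N+1)r$. The part of $J_i$ beyond $\|\hat\rho\|$ has length at most $C+2\leq r$. So there is an attached side $j$, and $\hat J_j$ covers all but $Kr$ of $J_i$. By symmetry, $J_i$ covers all but $Kr$ of $\hat J_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stability}]
Put $g=g(\rho)$ and $g'=g(\rho')$. By Lemma \ref{splice}, $D(\rho')=D(\rho)+\bfO(e^{-s})\leq C+2$. It therefore suffices to prove that
\begin{equation}\label{mcompare}
m(g')\geq m(g)-\bfO(L^{4N}e^{-s/2})
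\end{equation}
assuming only that both defects are at most $C+2$, since the reverse inequality then follows by symmetry.

Let $\hat\rho\in\calR$ represent $g$, with $D(\hat\rho)\leq C+1$. Call a side of $\rho$ \emph{changed} if $\gamma'_e\neq\gamma_e$ for its variable. Changed sides have length at least $s$. So Lemma \ref{match} assigns to each changed side $i$ a side $j=j(i)$ of $\hat\rho$. This assignment is injective and increasing, because the endpoints match up to $Kr$. By \eqref{agree} it satisfies $j(i^*)=j(i)^*$. Put
\[
v_i=\hat a_j^{-1}a_i,\qquad w_i=b_i^{-1}\hat b_j .
\]
By \eqref{track} we have $|v_i|,|w_i|\leq2Kr$. The value of $\hat y_j$ is $v_i\,\gamma(y_i)\,w_i$, where $\gamma(y_i)$ denotes the value of $y_i$ in $\rho$. By \eqref{pairing} and \eqref{agree}, the pair $(v_{i^*},w_{i^*})$ equals $(v_i,w_i)$ if $\varepsilon_i=1$, and $(w_i^{-1},v_i^{-1})$ if $\varepsilon_i=-1$. We can thus define a representation $\hat\rho'$, with the same template as $\hat\rho$, by giving $\hat y_{j(i)}$ the value $v_i\,\gamma'(y_i)\,w_i$ for every changed side $i$ and keeping all other values.

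Let $i<l$ be consecutive changed sides. The part of $\rho$ between them has value $b_i^{-1}a_l$. The part of $\hat\rho$ between $j(i)$ and $j(l)$ has value $w_i^{-1}(b_i^{-1}a_l)v_l^{-1}$. Neither value is affected by the change, and the initial and final parts behave in the same way. Multiplying out gives
\begin{equation}\label{primed}
\hat a'_{j(i)}=a'_iv_i^{-1},\qquad\hat b'_{j(i)}=b'_iw_i,\qquad g(\hat\rho')=g'.
\end{equation}
Multiplying by $v_i$ and $w_i$ changes the relevant Gromov products by at most $6Kr$. So the old and new values of $\hat y_{j(i)}$ are $s/2$--close. Hence $\hat\rho'\in\calR$, and Lemma \ref{splice} gives $D(\hat\rho')=D(\hat\rho)+\bfO(e^{-s/2})$.

The map $\hat\rho\mapsto\hat\rho'$ is injective. Indeed, by \eqref{primed} and \eqref{track}, $j(i)$ is the only side of $\hat\rho'$ whose endpoints in $\mt$ are within $2Kr$ of $a'_io$ and $b'_io$. So $\hat\rho'$ determines $j(i)$, then $v_i$ and $w_i$, and then $\hat\rho$. Now \eqref{mcompare} follows from \eqref{fewreps}, since $\phi$ is Lipschitz.
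\end{proof}

\section{Counting with adjustments}

We first deduce the other results of the introduction from Theorem \ref{thmD}.

\begin{proof}[Proof of Theorem \ref{thmA}]
The asymptotic formula is Theorem \ref{thmD} with $\theta=1$ and $F(g)=|g|-d(x,gy)$; see Lemma \ref{examples}.

A nontrivial conjugacy class has at least $c\,e^{\delta T/2}$ elements of length at most $T$, for some $c>0$ \cite{PP15}. So does the set of squares, because squaring is injective in $\Gamma$ and $|z^2|\leq2|z|$. Hence $P\neq0$ if $S$ contains a set $a\,\mathcal C\,b$.

Suppose that $S$ contains no such set. Freezing all variables of $\rho_g$ but one gives an admissible template $aYuY^{\pm1}b$, after replacing $Y$ by $Y^{-1}$ if necessary. The sign is not $+$, since $zuz=(zu)^2u^{-1}$. So the sign is $-$ and $u=\id$, and the value of $Y$ has length at most $C/2$. Therefore $t(\rho_g)\geq|g|-\bfO(1)$. Proposition \ref{structure}(ii) now gives $\sum|\zeta_f|\leq|g|/3+\bfO(1)$. The count is thus at most $T^{\bfO(1)}e^{\delta T/3}$, and $P=0$.
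\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Call a function of $T$ \emph{regular} if it has the form $P(T)e^{\delta T/2}+\bfO(e^{(\delta/2-\kappa)T})$ for some polynomial $P$ and some $\kappa>0$. For $g\neq\id$, let $\hat g$ be its primitive root, which generates its centralizer. By unfolding, the sum of $\theta_0$ over the conjugacy class $[g]$ equals $\ell(\hat g)$. So Theorem \ref{thmD}, applied to the functions in \eqref{axisweights}, shows that
\[
\Lambda_S(T)=\sum_{[g]\subset S,\ 0<\ell(g)\leq T}\ell(\hat g)
\]
is regular.

Let $\Lambda(T)$ be the same sum with $\ell(g)$ in place of $\ell(\hat g)$. Every class contains an element of length at most $\ell(g)+\bfO(1)$. So the classes with $g=\hat g^k$, $k\geq3$, contribute at most $T^{\bfO(1)}e^{\delta T/3}$ to either sum. Up to this error, $\Lambda-\Lambda_S$ is the sum of $\ell(\hat g)$ over those classes in $S$ with $g=\hat g^2$.

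The set $S'=\{z:z^2\in S\}$ is Diophantine. If $S'\neq\Gamma$, this last sum is at most $T^{\bfO(1)}e^{\delta T/4}$, by \eqref{longcoef} for $S'$. If $S'=\Gamma$, it equals $\Lambda_{S''}(T)$ up to $T^{\bfO(1)}e^{\delta T/3}$, where $S''\neq\Gamma$ is the Diophantine set of all squares. In both cases $\Lambda$ is regular. The number of closed geodesics to be counted is $\int_1^Td\Lambda(t)/t+\bfO(1)$, and integration by parts finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Myasnikov and Nikolaev \cite{MN} proved that, for a word $w$ as in the statement, the subgroup generated by $w(\Gamma)$ has infinite width: there is no bound on the number of values of $w^{\pm1}$ needed to write its elements. In particular $w(\Gamma)\neq\Gamma$ and $w(\Gamma)\neq\{\id\}$. Being invariant under conjugation, $w(\Gamma)$ contains a nontrivial conjugacy class, and Theorems \ref{thmA} and \ref{thmB} apply.

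Let $S_n$ be the set of products of $n$ commutators, or of $n$ squares, with $S_0=\{\id\}$. Then $G_n^\pm=S_n\smallsetminus S_{n-1}$, so the formulas for $G_n^\pm$ follow by subtraction. This set is nonempty, again by \cite{MN}. It therefore contains a nontrivial conjugacy class, and its polynomial in Theorem \ref{thmA} is nonzero.
\end{proof}

We now prove Theorem \ref{thmD}. By linearity we may assume that $\theta\geq0$. Let $\calN(T)$ be the sum to be estimated. Fix a large $L$, let $T\in[L,2L]$, and put
\[
r=\epsilon L,\qquad s=K_1r,\qquad s'=K_2s.
\]
We will choose $K_1\geq20K$ large, then $K_2$ large, and then $\epsilon$ small. The constants in exponents of the form $\bfO(r)$, $\bfO(s)$, $\bfO(s')$ will not depend on these choices. Call a quantity \emph{negligible} if it is $\bfO(e^{\delta T/2-\kappa L})$ for some $\kappa>0$ independent of $L$ and $T$.

\subsection{Freezing the adjustments}
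For $\rho\in\calR$ put
\[
\Psi(\rho)=\Phi(\rho)\,\theta(g(\rho)),\qquad G(\rho)=D(\rho)+F(g(\rho)).
\]
By Lemma \ref{exists} and \eqref{longcoef}, up to a negligible error,
\begin{equation}\label{unfold}
\calN(T)=\sum_{\rho\in\calR,\ \|\rho\|-G(\rho)\leq T}\Psi(\rho).
\end{equation}

Choose a partition of unity $(\psi_n)$ on $\bd$ consisting of $e^{\bfO(s)}$ functions, with $\|\psi_n\|\leq e^{\bfO(s)}$ and supports of diameter at most $e^{-s}/2$. One is obtained by normalizing tent functions centred at a maximal $e^{-s}/8$--separated set, whose cardinality is $e^{\bfO(s)}$ by (G1).

A \emph{cell} $\cell$ consists of the following data:
\begin{itemize}
\item an admissible template $Q$ satisfying (R1) and (R3), and a nonempty set $E$ of its variables;
\item a value $\gamma_e$ with $2r\leq|\gamma_e|\leq s'$ for each $e\notin E$;
\item two indices $n_e,n'_e$ for each $e\in E$.
\end{itemize}
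Suppose that $\rho\in\calR$ has this template and these values, and that $|\gamma_e|>s'$ for all $e\in E$. Then we put
\[
\omega_\cell(\rho)=\prod_{e\in E}\psi_{n_e}(\xi(\gamma_e))\,\psi_{n'_e}(\xi(\gamma_e^{-1})).
\]
Otherwise we put $\omega_\cell(\rho)=0$. We say that $\rho$ lies in $\cell$ if $\omega_\cell(\rho)>0$. We have $\sum_\cell\omega_\cell(\rho)=1$ unless all variables of $\rho$ have length at most $s'$. There are only $e^{\bfO(s')}$ such exceptions, which is negligible for small $\epsilon$. By \eqref{strong}, two representations in the same cell have $s$--close values at each $e\in E$.

Call $\rho$ \emph{good} if $D(\rho)\leq C+1$, $\|\rho\|\leq3L$ and $g(\rho)$ is $r$--generic. Discard the cells that contain no good representation. In each remaining cell choose a good $\rho_\cell$, and put $\Psi_\cell=\Psi(\rho_\cell)$ and $G_\cell=G(\rho_\cell)$. These numbers are uniformly bounded. By Lemma \ref{splice} and Proposition \ref{stability}, there is
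\[
\eta=L^{\bfO(1)}e^{-\min\{\alpha,1/2\}s}
\]
with the following property. Every $\rho$ in $\cell$ satisfies $D(\rho)\leq C+2$ and $|G(\rho)-G_\cell|\leq\eta$. If moreover $\|\rho\|\leq3L$ and $g(\rho)$ is $r$--generic, then $|\Psi(\rho)-\Psi_\cell|\leq\eta$. Define
\[
\Sigma(T)=\sum_\cell\Psi_\cell\sum_{\|\rho\|\leq T+G_\cell}\omega_\cell(\rho).
\]

\begin{lemma}\label{sandwich}
Up to negligible errors, $\Sigma(T-\eta)\leq\calN(T)\leq\Sigma(T+\eta)$.
\end{lemma}

\begin{proof}
Every representation contributing to \eqref{unfold} or to $\Sigma(T\pm\eta)$ has defect at most $C+2$. Its value lies in $S$ and has length at most $T+\bfO(1)$. By \eqref{longcoef} and \eqref{fewreps} there are at most $L^{\bfO(1)}e^{\delta T/2}$ such representations. By Proposition \ref{generic} and \eqref{fewreps}, those whose value is not $r$--generic are negligible in number.

The remaining representations in \eqref{unfold} with $\Psi(\rho)\neq0$ are good, so none of their cells was discarded. Replacing $\Psi(\rho)$ by $\Psi_\cell$ costs at most $\eta L^{\bfO(1)}e^{\delta T/2}$ in total, which is negligible. Replacing $G(\rho)$ by $G_\cell$ moves the threshold $T$ by at most $\eta$.
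\end{proof}

\subsection{The main term at one scale}

\begin{lemma}\label{onescale}
There is $\kappa>0$ such that for each large $L$ there is a polynomial $P_L$, of degree less than $N$, with
\[
e^{-\frac\delta2T}\calN(T)=P_L(T)+\bfO(e^{-\kappa L})\qquad\text{for }T\in[L,2L].
\]
\end{lemma}

\begin{proof}
We evaluate $\Sigma(T)$ for $T\in[L-1,2L+1]$. Fix a cell, put $k=|E|$, and let
\[
R=R_\cell(T)=\tfrac12\Big(T+G_\cell-\sum_i|u_i|\Big)-\sum_{e\notin E}|\gamma_e|.
\]
For small $\epsilon$ we have $R\geq ks'$. For $e\in E$, let $\nu_e$ be the measure on $(s',\infty)$ to which each $\gamma$ with $|\gamma|>s'$ contributes the mass $\psi_{n_e}(\xi(\gamma))\psi_{n'_e}(\xi(\gamma^{-1}))$ at the point $|\gamma|$. The inner sum in $\Sigma(T)$ is the measure of $\{\sum t_e\leq R\}$ under $\prod_{e\in E}\nu_e$.

Put $\beta_e=\mu(\psi_{n_e})\mu(\psi_{n'_e})$. By Proposition \ref{sector}, for $t\geq s'$,
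\[
\nu_e((s',t])=\beta_e\int_{s'}^te^{\delta u}\,du+\bfO\big(e^{\bfO(s)-\kappa_0s'}e^{\delta t}\big).
\]
Replace the measures $\nu_e$ by $\beta_ee^{\delta u}du$, one at a time. Under either measure, the integral of $e^{-\delta u}$ over $(s',R]$ is $\bfO(L)$. So the total error is at most $L^{\bfO(1)}e^{\bfO(s)-\kappa_0s'}e^{\delta R}$. What remains is $\prod\beta_e$ times
\[
\int_{ks'}^Re^{\delta u}\frac{(u-ks')^{k-1}}{(k-1)!}\,du=e^{\delta R}p_k(R-ks')-e^{\delta ks'}p_k(0),
\]
where $p_k$ is the polynomial of degree $k-1$ that solves $p_k'+\delta p_k=u^{k-1}/(k-1)!$.

We now sum over the cells. There are $e^{\bfO(r)}$ templates and $e^{\bfO(s)}$ choices of indices. The sum of $\exp(-\delta\sum_{e\notin E}|\gamma_e|)$ over the short values is $L^{\bfO(1)}$. So the errors add up to at most $L^{\bfO(1)}e^{\bfO(s)-\kappa_0s'}e^{\delta T/2}$, which is negligible for large $K_2$. The terms $e^{\delta ks'}p_k(0)$ add up to at most $e^{\bfO(s')}$, which is negligible for small $\epsilon$. Hence $\Sigma(T)=P_L(T)e^{\delta T/2}$ up to a negligible error, where
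\[
P_L(T)=\sum_\cell\Psi_\cell\,e^{\delta(R_\cell(T)-T/2)}\,p_k\big(R_\cell(T)-ks'\big)\prod_{e\in E}\beta_e .
\]
This is a polynomial of degree less than $N$, because $R_\cell(T)-T/2$ does not depend on $T$.

The sum of $\prod\beta_e$ over all choices of indices is bounded. So $P_L$ and its derivative are at most $L^{\bfO(1)}e^{\bfO(r)}$ in absolute value on $[0,3L]$. Replacing $T$ by $T\pm\eta$ therefore changes $P_L(T)e^{\delta T/2}$ by at most $\eta L^{\bfO(1)}e^{\bfO(r)}e^{\delta T/2}$. This is negligible for large $K_1$, and Lemma \ref{sandwich} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmD}}
Let $L_j=(3/2)^j$. By Lemma \ref{onescale}, $P_{L_{j+1}}-P_{L_j}=\bfO(e^{-\kappa L_j})$ on $[\frac32L_j,2L_j]$. All norms on the polynomials of degree less than $N$ are equivalent. After rescaling this interval to $[\frac32,2]$, we see that the coefficient of $T^i$ in the difference is $\bfO(L_j^{-i}e^{-\kappa L_j})$.

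Consequently $P_{L_j}$ converges to a polynomial $P$, and $P-P_{L_j}=\bfO(e^{-\kappa L_j})$ on $[L_j,2L_j]$. These intervals cover a half-line, so
\[
e^{-\frac\delta2T}\calN(T)=P(T)+\bfO(e^{-\kappa T/2}).
\]
The exponent depends only on $M$, $S$ and $\alpha$. \qed

\appendix
\section{Orbit counting with Lipschitz weights}\label{appendix}

We prove Proposition \ref{sector}. Write $b_\eta(x,x')=\lim_{z\to\eta}(d(x,z)-d(x',z))$, so that $b_\eta(o,x)=2(\eta|x)-d(o,x)$. Describe $v\in T^1\mt$, with base point $\pi v$, by its backward endpoint $\xi$, its forward endpoint $\eta$, and $\tau=b_\eta(o,\pi v)$. The lift of $m_{\rm BM}$ is $e^{2\delta(\xi|\eta)}d\mu(\xi)\,d\mu(\eta)\,d\tau$.

By normalizing a cutoff function, choose a Lipschitz function $k\geq0$ on $\bd\times\bd$ that vanishes near the diagonal and satisfies $\int k(\xi,\eta)\,d\mu(\xi)=1$ for every $\eta$. For small $\epsilon$, let $\chi\geq0$ be the even tent function of integral $1$ supported in $[-\epsilon,\epsilon]$. Define
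\begin{align*}
f_1(v)&=\psi_1(\eta)\,k(\xi,\eta)\,e^{-2\delta(\xi|\eta)}\,\chi(b_\eta(o,\pi v)),\\
f_2(v)&=\psi_2(\xi)\,k(\eta,\xi)\,e^{-2\delta(\xi|\eta)}\,\chi(b_\xi(o,\pi v)).
\end{align*}
These functions are supported in a fixed compact set, and $f_i$ has integral $\mu(\psi_i)$. The endpoint maps and the Busemann cocycle are H\"older (see \cite[Section 3]{Hon}). So $f_i$ has H\"older norm $\bfO(\epsilon^{-2}\|\psi_i\|)$, for an exponent depending only on $M$. Put $H=\|\psi_1\|\|\psi_2\|$. Applying Theorem \ref{mixing} to the sums of $f_1$ and $f_2$ over $\Gamma$ gives
\begin{equation}\label{corr}
\sum_\gamma I(\gamma,t)=\mu(\psi_1)\mu(\psi_2)+\bfO(H\epsilon^{-4}e^{-\kappa t}),\qquad I(\gamma,t)=\int f_1(v)f_2(\gamma^{-1}\mathcal G_tv)\,dm_{\rm BM}(v).
\end{equation}
We may assume that $\kappa<\min\{1,\delta\}$.

Substitute $\eta=\gamma\zeta$, so that $d\mu(\eta)=e^{\delta(2(\zeta|\gamma^{-1}o)-|\gamma|)}d\mu(\zeta)$. Then $e^{\delta|\gamma|}I(\gamma,t)$ is the integral, against $d\mu(\xi)\,d\mu(\zeta)\,d\tau$, of
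\begin{multline*}
\psi_1(\gamma\zeta)\,\psi_2(\gamma^{-1}\xi)\,k(\xi,\gamma\zeta)\,k(\zeta,\gamma^{-1}\xi)\,e^{2\delta((\zeta|\gamma^{-1}o)-(\zeta|\gamma^{-1}\xi))}\\
\times\chi(\tau)\,\chi\big(\tau+t-|\gamma|+2(\xi|\gamma o)-2(\xi|\gamma\zeta)\big).
\end{multline*}

Let $t$ be large. Where this integrand is nonzero, $\pi v$ is within $\bfO(1)$ of $o$ and $\pi\mathcal G_tv$ is within $\bfO(1)$ of $\gamma o$. Hence $|\gamma|=t+\bfO(1)$, and both $(\xi|\gamma o)$ and $(\zeta|\gamma^{-1}o)$ are bounded. For such $\gamma$, these two products are also bounded wherever $k(\xi,\xi(\gamma))\,k(\zeta,\xi(\gamma^{-1}))\neq0$.

When they are bounded, the identity $(\gamma\zeta|\gamma o)=|\gamma|-(\zeta|\gamma^{-1}o)$ shows that $\gamma\zeta$ is within $\bfO(e^{-t})$ of $\xi(\gamma)$. Likewise $\gamma^{-1}\xi$ is within $\bfO(e^{-t})$ of $\xi(\gamma^{-1})$. Using \eqref{perturb} and the normalization of $k$, we obtain
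\[
e^{\delta|\gamma|}I(\gamma,t)=\psi_1(\xi(\gamma))\,\psi_2(\xi(\gamma^{-1}))\,(\chi*\chi)(t-|\gamma|)+\bfO(H\epsilon^{-3}e^{-t}).
\]
Only $\bfO(e^{\delta t})$ elements $\gamma$ contribute, so \eqref{corr} becomes
\[
\sum_{\gamma\neq\id}e^{-\delta|\gamma|}\psi_1(\xi(\gamma))\,\psi_2(\xi(\gamma^{-1}))\,(\chi*\chi)(t-|\gamma|)=\mu(\psi_1)\mu(\psi_2)+\bfO(H\epsilon^{-4}e^{-\kappa t}).
\]
For bounded $t$ this holds trivially. Multiply by $e^{\delta t}$ and integrate over $0\leq t\leq T\pm2\epsilon$. All terms are nonnegative, so the two integrals bound the sum over $0<|\gamma|\leq T$ from above and below, up to a factor $1+\bfO(\epsilon)$. That sum therefore equals
\[
\mu(\psi_1)\mu(\psi_2)\frac{e^{\delta T}}\delta+\bfO\big(H(\epsilon+\epsilon^{-4}e^{-\kappa T})e^{\delta T}\big).
\]
Taking $\epsilon=e^{-\kappa T/5}$ proves the proposition with $\kappa_0=\kappa/5$. \qed

\end{document}
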